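\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\cO{\mathcal O}
\newcommand\cI{\mathcal I}
\newcommand\cG{\mathcal G}
\newcommand\cX{\mathcal X}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fg{\mathfrak g}
\newcommand\fo{\mathfrak o}
\newcommand\fs{\mathfrak s}
\newcommand\GL{\mathrm{GL}}
\newcommand\md{\operatorname{mod}}
\newcommand\ord{\operatorname{ord}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title{Vinberg's bound for jets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
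We prove that the complexity of a reductive group action on a smooth variety bounds the growth of its orbits over $\C[t]/t^m$ and over $\Z/p^m$. For spherical varieties we show that the universal stabilizer is semi log canonical, and that its main component is normal with rational singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic theorem of Vinberg \cite{Vi} limits the number of parameters in any family of orbits of a connected reductive group $G$. If $G$ acts on a variety $X$, and $B\subset G$ is a Borel subgroup, then
$$\md(G:X)\;\le\;\md(B:X)\;=\;c.$$
Here $c$ is the \emph{complexity} of $X$, the codimension of a general $B$-orbit. The \emph{modality} of an action of a group $H$ on a variety $Y$ is
$$\md(H:Y)=\max_\delta\big(\dim\{y\in Y:\dim Hy=\delta\}-\delta\big).$$
So an invariant which can be read off at a general point controls the orbits everywhere. In particular a \emph{spherical} variety, one with $c=0$, has finitely many orbits; see also \cite{Br1}.

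Many classification problems are posed over a ring such as $\Z/p^m$ or $\C[t]/t^m$. Examples include similarity of matrices \cite{AOPV}, relative positions of flags \cite{OPV} and orbits of linear groups \cite{Ro}. Problems with a finite answer over a field can acquire moduli over these rings. Does the complexity still bound their number?

The obvious approach is to repeat Vinberg's argument. But $G(\C[t]/t^m)$ is not reductive, and the statement about $B$ becomes false. Already for $\GL_3$ the number of Borel orbits on the flag variety over such a ring grows with the residue field once $m$ is large \cite{OPV}, although the complexity is zero.

The statement about $G$ does survive when $c=0$. By work of Luna--Vust \cite{LV} and Gaitsgory--Nadler \cite{GN}, the $G(\C[[t]])$-orbits on the loop space of a spherical homogeneous space form a countable set, and Sakellaridis \cite{Sak} gave a $p$-adic version. These results work by listing the orbits. For $c>0$ no such list is available in general, and we know of no earlier bound in terms of $c$.

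In this paper we prove the bound for every value of $c$. In place of a list of orbits we use a single ideal on $X$, and show that it is log canonical. We then apply the case $c=0$ to the singularities of stabilizers.

\subsection{Results and outline}

Let $X$ be a smooth irreducible $G$-variety of dimension $n$ over $\C$. Write $d=n-c$ for the dimension of a general $B$-orbit. The \emph{rank} $r$ of $X$ is the rank of the lattice of weights of $B$-eigenfunctions in $\C(X)$. Put $R_m=\C[t]/t^m$, and regard $X(R_m)$ as a variety, the $(m-1)$-st jet scheme of $X$.

\begin{thm}\label{thm.jets}
For every $m\ge1$,
$$m\cdot\md(G:X)\;\le\;\md\big(G(R_m):X(R_m)\big)\;\le\;m\cdot c.$$
\end{thm}

For the arithmetic version let $F$ be a finite extension of $\Q_p$, with ring of integers $\fo$, uniformizer $\varpi$ and residue field of size $q$. Let $\cG$ be a smooth affine group scheme over $\fo$ acting on a smooth separated $\fo$-scheme $\cX$ of finite type. Suppose that over $\overline F\cong\C$ they become a pair $(G,X)$ as above.

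\begin{thm}\label{thm.count}
The number $N_m$ of orbits of $\cG(\fo/\varpi^m)$ on $\cX(\fo/\varpi^m)$ satisfies
$$N_m=O\big(m^r q^{cm}\big)\qquad\text{as }m\to\infty.$$
\end{thm}

Now consider the universal stabilizer, in its Lie algebra and group forms:
$$Z=\{(\xi,x):\xi_x=0\}\subset\fg\times X,\qquad I=\{(g,x):gx=x\}\subset G\times X.$$
Both carry the scheme structure given by these equations.

\begin{thm}\label{thm.sing}
\begin{enumerate}
\item[(a)] If $X$ is spherical then $Z$ and $I$ are reduced local complete intersections of dimension $\dim G$, and they are semi log canonical.
\item[(b)] If $X$ is spherical then the normalization of every irreducible component of $Z$ has rational singularities, and the component dominating $X$ is normal.
\item[(c)] Suppose that $X$ is complete, or is a representation of $G$. If $Z$ or $I$ is semi log canonical of dimension $\dim G$ then $X$ is spherical.
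\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item Both exponents in Theorem \ref{thm.count} are attained, for every $r$ and $c$; see Section \ref{sec.smith}.
\item We do not determine the exact growth rate of a given action, and it can be smaller than $c$. Conjugation of $3\times3$ matrices has $c=4$, whereas $N_m$ grows like $q^{3m}$ \cite{AOPV}.
\item For square matrices under left and right multiplication, the statements about $Z$ and its main component are due to Segal and Tseu \cite[\S4.4]{ST}. We use two steps of their argument, which we recall in Section \ref{sec.smith}.
\end{enumerate}
\end{rem}

Section \ref{sec.jets} relates orbits on jets to singularities, and Section \ref{sec.smith} reviews the standard example. We prove Theorems \ref{thm.jets} and \ref{thm.count} in Section \ref{sec.general}, and Theorem \ref{thm.sing} in Section \ref{sec.spherical}. In Section \ref{sec.compare} we specialize to some schemes that appear in the literature.

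\subsection{AI disclosure}
This paper was written by an AI system, Claude.

\section{Jets and stabilizers}\label{sec.jets}

We need two criteria that detect singularities from the dimensions of jet schemes.

\begin{thm}[\cite{Mu}]\label{thm.mustata}
Let $M$ be a smooth variety, $\cI$ a non-zero ideal sheaf with zero scheme $W$, and $\lambda>0$. The pair $(M,\cI^\lambda)$ is log canonical if and only if $\dim W(R_m)\le m(\dim M-\lambda)$ for all $m\ge1$.
\end{thm}

Equivalently, the arcs along which $\cI$ has order at least $m$ form a set of codimension at least $\lambda m$.

\begin{thm}[{\cite[Prop.~2.13 and Cor.~3.17]{EI}}]\label{thm.ei}
A reduced local complete intersection $W$ of pure dimension is semi log canonical if and only if $\dim W(R_m)\le m\dim W$ for all $m\ge1$.
\end{thm}

Let $\gamma\in X(\C[[t]])$ be an arc. The infinitesimal action is a map of free modules
$$\fg[[t]]\longrightarrow\gamma^*T_X.$$
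Write its cokernel as $\bigoplus_{i=1}^n\C[[t]]/t^{e_i}$, with $0\le e_1\le\dots\le e_n\le\infty$. Modulo $t^m$ this map is the derivative of the orbit map of $G(R_m)$. Hence the orbit of $\gamma$ in $X(R_m)$ has dimension
\begin{equation}\label{eq.delta}
\delta_m(\gamma)=\sum_{i=1}^n\max(m-e_i,0).
\end{equation}

Let $\Lambda\subset T^*X$ be the zero scheme of the moment map, and abbreviate $\md(G(R_m):X(R_m))$ to $\md_m$.

\begin{lem}\label{lem.burnside}
We have
$$\dim Z(R_m)=\dim I(R_m)=m\dim G+\md_m,\qquad \dim\Lambda(R_m)=mn+\md_m.$$
\end{lem}

\begin{proof}
Take a point of $X(R_m)$ whose orbit has dimension $\delta$. The fibres of $I(R_m)$ and $Z(R_m)$ over it are its stabilizer and the Lie algebra of its stabilizer, so they have dimension $m\dim G-\delta$. The fibre of $\Lambda(R_m)$ is the kernel of the transpose of the infinitesimal action, so it has dimension $mn-\delta$. Now stratify $X(R_m)$ by $\delta$.
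\end{proof}

\section{Review of the Smith normal form}\label{sec.smith}

Let $X$ be the space of $k\times k$ matrices, with $G=\GL_k\times\GL_k$ acting by left and right multiplication. Here $c=0$ and $r=k$. Over either $R_m$ or $\fo/\varpi^m$ the orbits are indexed by sequences
$$0\le\lambda_1\le\dots\le\lambda_k\le m,$$
so there are $\binom{m+k}{k}$ of them. Multiplying $X$ by an affine space with trivial action shows that Theorem \ref{thm.count} cannot be improved.

In this example
$$Z=\{(p_1,p_2,a):p_1a=ap_2\}.$$
Segal and Tseu \cite[\S4.4]{ST} study it in three steps.
\begin{enumerate}
\item There are finitely many orbits on each jet scheme, so $Z$ is semi log canonical and its components are seminormal.
\item A connectedness statement about fibres shows that the normalization of the main component is a bijection. So that component is normal.
\item On the main component the conductor is the Cartier divisor $\det a=0$. It follows that the component is Gorenstein and klt, hence has rational singularities.
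\end{enumerate}
We shall follow the first two steps. The third is not available in general. For $\GL_2$ acting on $\C^2$ the main component is $\{\xi v=0,\ \det\xi=0\}$. This is the cone over $\mathbb P^1\times\mathbb P^2$, which is not $\Q$-Gorenstein.

\begin{rem}
The other components of $Z$ need not be normal. Take $k=2$ and the component where $a$ generically has rank one. Its quotient by the rescaling of $a$ is the hypersurface where $p_1$ and $p_2$ share an eigenvalue. This has two branches along the divisor where they share both.
\end{rem}

\section{Varieties of arbitrary complexity}\label{sec.general}

\subsection{An ideal of minors}

Let $\fa\subset\cO_X$ be the ideal generated by the $d\times d$ minors of
$$\fg\otimes\cO_X\longrightarrow T_X.$$
It is non-zero and $G$-stable. Note that the size of the minors comes from $B$, although the map comes from $G$. Along an arc we have $\ord_\gamma\fa=e_1+\dots+e_d$, so \eqref{eq.delta} gives
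\begin{equation}\label{eq.lower}
\delta_m(\gamma)\;\ge\;\max(dm-\ord_\gamma\fa,\;0).
\end{equation}

Let $\pi:Y\to X$ be a proper birational $G$-equivariant map with $Y$ smooth. For a prime divisor $E\subset Y$ we write
$$a(E)=1+\ord_EK_{Y/X},\qquad b(E)=\ord_E\fa.$$
To compare these numbers we use the following theorem of Panyushev.

\begin{thm}[\cite{Pa}]\label{thm.pan}
If $E$ is a smooth irreducible $G$-stable subvariety of a smooth $G$-variety $Y$, then the normal bundle of $E$ has the same complexity as $Y$.
\end{thm}

\begin{lem}\label{lem.key}
If $E\subset Y$ is a smooth $G$-stable prime divisor then $b(E)\le a(E)$. If equality holds then $\ord_Ef=0$ for every non-zero $f\in\C(X)^B$.
\end{lem}

\begin{proof}
Choose coordinates $y_1,\dots,y_n$ at a general point $e\in E$, with $E=\{y_1=0\}$. Since $E$ is $G$-stable, each $\xi\in\fg$ acts by a logarithmic vector field
$$h_1\,y_1\partial_1+h_2\,\partial_2+\dots+h_n\,\partial_n.$$
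Its action on the normal bundle of $E$ is given by the same formula, with the $h_i$ restricted to $E$ and with $y_1$ as the fibre coordinate. So the rank of
$$\fb\longrightarrow T_Y(-\log E)|_e$$
is the dimension of the $B$-orbit of a non-zero normal vector at $e$. By Theorem \ref{thm.pan} this is $d$.

Hence there are $\xi_1,\dots,\xi_d\in\fb$ which extend to a basis $\xi_1,\dots,\xi_d,\tau_{d+1},\dots,\tau_n$ of $T_Y(-\log E)$ near $e$. The section
\begin{equation}\label{eq.wedge}
d\pi(\xi_1\wedge\dots\wedge\xi_d)\wedge d\pi(\tau_{d+1}\wedge\dots\wedge\tau_n)
\end{equation}
of $\pi^*\det T_X$ vanishes along $E$ to order exactly $a(E)$. By equivariance the coefficients of the first factor lie in $\fa\cdot\cO_Y$, and the second factor is regular. So $b(E)\le a(E)$.

Now suppose that $f\in\C(X)^B$ has $\ord_Ef\ne0$. As $e$ is general, $df/f$ is a logarithmic form near $e$. It kills each $\xi_i$, and its value on $y_1\partial_1$ at $e$ is $\ord_Ef$. So we may take $\tau_{d+1}=y_1\partial_1$. Then the second factor of \eqref{eq.wedge} vanishes along $E$, and $b(E)<a(E)$.
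\end{proof}

By functorial resolution \cite[Ch.~3]{Ko} we can take $\pi$ to be a $G$-equivariant log resolution of $\fa$. Let $E_j$ be the components of the associated simple normal crossing divisor. They are $G$-stable because $G$ is connected.

\begin{prop}\label{prop.lc}
The pair $(X,\fa)$ is log canonical. At most $r$ of the divisors $E_j$ through any point of $Y$ satisfy $a(E_j)=b(E_j)$.
\end{prop}

\begin{proof}
The first statement is immediate from Lemma \ref{lem.key}.

For the second, suppose that $E_1,\dots,E_k$ all satisfy the equality, and fix a component of their intersection. For $w\in\Q_{>0}^k$ let $v_w$ be the monomial valuation along this component with weights $w$. It is $G$-invariant. When $w$ is a primitive integer vector we have $v_w=\ord_E$, where $E$ is a smooth $G$-stable divisor obtained by successively blowing up strata. Then
$$a(E)=\sum w_j\,a(E_j)=\sum w_j\,b(E_j)=b(E).$$
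So by Lemma \ref{lem.key} every $v_w$ is trivial on $\C(X)^B$.

Choose $B$-eigenfunctions $f_1,\dots,f_r$ whose weights are a basis of the weight lattice of $X$. Every $B$-eigenfunction is a Laurent monomial in these times a $B$-invariant. A $G$-invariant valuation is determined by its values on $B$-eigenfunctions (\cite{LV}, see \cite[\S19]{Ti}). Therefore the map
$$\Q^k_{>0}\longrightarrow\Q^r,\qquad w\mapsto\big(v_w(f_1),\dots,v_w(f_r)\big)$$
is injective. It is also piecewise linear, so $k\le r$.
\end{proof}

For spherical $X$ the first statement is close to the known existence of log canonical anticanonical divisors, \emph{cf.}~\cite{AB}.

\subsection{The modality of the jets}

\begin{proof}[Proof of Theorem \ref{thm.jets}]
Let $W\subset X(R_m)$ be the locus where the orbit has dimension $\delta$. By \eqref{eq.lower}, every arc lying over $W$ has $\ord_\gamma\fa\ge dm-\delta$. Since $X$ is smooth, these arcs form a set of codimension $mn-\dim W$. So Proposition \ref{prop.lc} and Theorem \ref{thm.mustata} give
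$$mn-\dim W\;\ge\;dm-\delta,$$
an inequality which is trivial if the right side is not positive. Thus $\dim W-\delta\le mc$.

For the lower bound choose a smooth $G$-stable locally closed $\Sigma\subset X$ on which all orbits have the same dimension $\delta$, and such that $\dim\Sigma-\delta=\md(G:X)$. The map $\fg\otimes\cO_\Sigma\to T_\Sigma$ has constant rank, so every orbit in $\Sigma(R_m)$ has dimension $m\delta$. And $\dim\Sigma(R_m)=m\dim\Sigma$.
\end{proof}

\subsection{The number of orbits}

Now we work in the setting of Theorem \ref{thm.count}. We linearize the count, as in \cite{Ro}, and then estimate an Igusa integral.

Write $\fg_\fo$ for the Lie algebra of $\cG$. A point $x\in\cX(\fo)$ has elementary divisors $e_i$ just as an arc does. We define $\delta_m(x)$ by \eqref{eq.delta}, and \eqref{eq.lower} still holds.

\begin{lem}\label{lem.size}
The orbit of $x$ in $\cX(\fo/\varpi^m)$ has size $q^{\delta_m(x)}$, up to a factor bounded above and below independently of $x$ and $m$.
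\end{lem}

\begin{proof}
Let $s=\ord(p^2)$ and let $\Gamma=\exp(p^2\fg_\fo)$. This is a subgroup of finite index in $\cG(\fo)$, and $\exp$ carries Haar measure to Haar measure \cite{DDMS}. Since $\cG$ is smooth, $\cG(\fo)$ surjects onto $\cG(\fo/\varpi^m)$. So it is enough to treat the orbit of $\Gamma$.

Choose an affine open $\operatorname{Spec}A\subset\cX$ containing $x$. An element $\xi\in\fg_\fo$ acts on $A$ as a derivation, and for $f\in A$ we have
$$f\big(\exp(p^2\xi)x\big)-f(x)=\sum_{j\ge1}\frac{p^{2j}}{j!}\,\xi_x(\xi^{j-1}f).$$
If the tangent vector $\xi_x$ has order $e$ then the terms with $j\ge2$ have order greater than $s+e$. The first term has order at least $s+e$, with equality for some $f$. So $\exp(p^2\xi)$ fixes $x$ modulo $\varpi^m$ exactly when $p^2\xi_x\equiv0$ modulo $\varpi^m$.

It follows that the stabilizer has index $q^{\sum\max(m-s-e_i,0)}$ in $\Gamma$. This exponent differs from $\delta_m(x)$ by at most $ns$.
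\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.count}]
Give $\cX(\fo)$ the measure for which each residue class modulo $\varpi^m$ has mass $q^{-nm}$. The number of orbits is the sum over all points of the reciprocal of the size of the orbit. So by Lemma \ref{lem.size} and \eqref{eq.lower},
$$N_m\;\ll\;q^{nm}\int_{\cX(\fo)}q^{-\delta_m(x)}\,dx\;\le\;q^{cm}\int_{\cX(\fo)}\min\big(q^{\ord_x\fa},\,q^{dm}\big)\,dx.$$

Take the log resolution $Y$ to be defined over $F$. The preimage of $\cX(\fo)$ in $Y(F)$ is compact. So up to constants the last integral is bounded by a finite sum of integrals of the form
$$\int_{\fo^k}\;\prod_j|y_j|^{a_j-1}\cdot\min\Big(\prod_j|y_j|^{-b_j},\;q^{dm}\Big)\,dy,$$
where $(a_j,b_j)=(a(E_j),b(E_j))$ runs over the divisors through one point. Such an integral is at most
$$\prod_j\int_\fo|y|^{a_j-1}\min\big(|y|^{-b_j},\,q^{dm}\big)\,dy.$$
A factor with $a_j>b_j$ is bounded independently of $m$, and a factor with $a_j=b_j$ is $O(m)$. By Proposition \ref{prop.lc} there are no other factors, and at most $r$ are of the second kind.
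\end{proof}

\section{Spherical varieties}\label{sec.spherical}

\subsection{The singularities of \texorpdfstring{$Z$}{Z}}

\begin{proof}[Proof of Theorem \ref{thm.sing}(a)]
By Theorem \ref{thm.jets} and Lemma \ref{lem.burnside} we have $\dim Z(R_m)=m\dim G$ for all $m$. Locally $Z$ is cut out by $n$ equations in $\fg\times X$, so the case $m=1$ shows that it is a local complete intersection of pure dimension $\dim G$. The case $m=2$ shows that it is smooth at the general point of each component, hence reduced. Now apply Theorem \ref{thm.ei}. The same argument works for $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sing}(c)]
The dimension hypothesis makes the scheme a local complete intersection. By Theorem \ref{thm.ei} and Lemma \ref{lem.burnside} each $X(R_m)$ has finitely many orbits. In particular $X$ has an open orbit $X^\circ$.

Put $K=\C((t))$. By the implicit function theorem each $G(\C[[t]])$-orbit in $X^\circ(K)$ is $t$-adically open. So each orbit in $X^\circ(K)\cap X(\C[[t]])$ is the full preimage of an orbit in some $X(R_m)$, and there are countably many of them.

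If $X$ is complete this intersection is all of $X^\circ(K)$. If $X$ is a representation then any point of $X^\circ(K)$ can be moved into it by multiplying by a power of $t$. In both cases $X^\circ(K)$ has countably many $G(\C[[t]])$-orbits. By \cite[Thm.~3.2.1]{GN} this property characterizes spherical homogeneous spaces.
\end{proof}

For the rest of this section $X$ is spherical. Over a $G$-orbit $O\subset X$ the stabilizer algebras form a vector bundle of total dimension $\dim G$. Write $Z_O$ for its closure in $Z$. These closures are the irreducible components of $Z$.

\begin{lem}\label{lem.seminormal}
Each $Z_O$ is seminormal.
\end{lem}

\begin{proof}
We may assume $n>0$. Let $\cI$ be the ideal of $Z$. The pair $(\fg\times X,\cI^n)$ is log canonical by Theorem \ref{thm.mustata}. Since $Z_O$ has codimension $n$, blowing up its generic point gives a divisor of log discrepancy zero. So $Z_O$ is a log canonical centre.

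Locally we can replace $\cI^n$ with the sum of the divisors of $n$ general elements of $\cI$, and both statements remain true. Log canonical centres of a log canonical pair are seminormal \cite[Thm.~9.1]{Fu}.
\end{proof}

\subsection{Resolutions and slices}

Fix an orbit $O$. It is spherical, by Vinberg's theorem. Choose a smooth $G$-variety $Y$ with a projective equivariant map $\pi:Y\to\overline O$ which is an isomorphism over $O$, and such that:
\begin{enumerate}
\item $D=Y\setminus O$ is a simple normal crossing divisor, and $\fg\otimes\cO_Y\to T_Y(-\log D)$ is surjective.
\item The preimage of each smaller orbit closure is a union of components of $D$.
\end{enumerate}
To find $Y$, blow up the smaller orbit closures, dominate an equivariant completion by a smooth projective toroidal embedding of $O$, and take the part lying over $\overline O$. Smooth complete toroidal embeddings have property (1); see \cite{BB} or \cite[\S\S29--30]{Ti}.

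Let $S\subset\fg\times Y$ be the total space of the kernel of the map in (1). Then
$$f:S\longrightarrow\fg\times X$$
is a resolution of singularities of $Z_O$. Brion \cite{Br2} used this bundle and its Koszul complex to prove vanishing theorems on $Y$. We shall use them locally over $X$, after passing to a slice.

\begin{lem}\label{lem.slice}
For each orbit $O'$ there is a locally closed $V\subset X$, isomorphic to a vector space, such that $G\times V\to X$ is smooth and $V\cap O'=\{0\}$. The intersection of $V$ with any $G$-orbit is stable under rescaling, and is a finite disjoint union of varieties of the form $(\C^*)^a\times\C^b$.
\end{lem}

\begin{proof}
By the local structure theorem (\cite{BLV}, \cite[\S15]{Ti}) there is a parabolic subgroup $P=P_uL$ and an open subset of $X$ of the form $P_u\times M$. Here $M$ is an affine spherical $L$-variety, and $M\cap O'$ is its closed orbit. Since $M$ is smooth, Luna's slice theorem \cite{Lu} gives $M\cong L\times^HV$ for a reductive subgroup $H$ and a representation $V$. This proves the first sentence.

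As $M$ is spherical, a Borel subgroup of $H^\circ$ has a dense orbit in $V$, and hence finitely many orbits. Each is isomorphic to some $(\C^*)^a\times\C^b$. Rescaling permutes this finite set of orbits, so it preserves each one.
\end{proof}

Take $O'\subset\overline O\setminus O$, and let $Y'$, $D'$ and $S'$ be the base changes of $Y$, $D$ and $S$ to $V$. Since $G\times V\to X$ is smooth, $Y'$ is smooth and $D'$ has simple normal crossings. There is an exact sequence
\begin{equation}\label{eq.normal}
0\to T_{Y'}(-\log D')\to T_Y(-\log D)|_{Y'}\to\pi^*N_{V/X}\to0
\end{equation}
whose last term is trivial.

Every orbit meeting $V\setminus0$ contains $O'$ in its boundary, by rescaling. So $V\cap\overline{O'}=\{0\}$, and by property (2) the reduced fibre $E\subset Y'$ over $0$ is a union of components of $D'$.

\begin{lem}\label{lem.hodge}
The group $H^i\big(E,\Omega^j_Y(\log D)|_E\big)$ vanishes for $i>j$. If $O$ is open in $X$ then it also vanishes for $i=j>0$, and equals $\C$ for $i=j=0$.
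\end{lem}

\begin{proof}
By \eqref{eq.normal} the sheaf is filtered by copies of $\Omega^{j'}_{Y'}(\log D')|_E$ with $j'\le j$. So it is enough to prove the statements with $(Y',D')$ in place of $(Y,D)$.

Let $U=V\cap O=Y'\setminus D'$, and let $\iota:U\to Y'$ be the inclusion. With its stupid filtration, $\Omega^\bullet_{Y'}(\log D')$ is the filtered de Rham complex of $R\iota_*\Q$. The subcomplex $\Omega^\bullet_{Y'}(\log D')(-E)$ corresponds to the extension by zero from $Y'\setminus E$, so the quotient corresponds to $(R\iota_*\Q)|_E$. Since $E$ is projective the Hodge spectral sequence degenerates \cite{Sai}, giving
$$H^i\big(E,\Omega^j_{Y'}(\log D')|_E\big)=\operatorname{gr}_F^jH^{i+j}\big(E,(R\iota_*\C)|_E\big).$$
By proper base change the cohomology on the right is that of the intersection of $U$ with a small ball around $0$. As $U$ is stable under rescaling, restriction from $H^{i+j}(U)$ is an isomorphism of mixed Hodge structures. So the group in question is $\operatorname{gr}^j_FH^{i+j}(U)$.

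By Lemma \ref{lem.slice} only Hodge types $(k,k)$ occur in $H^*_c(U)$. The same holds for $H^*(U)$ by Poincar\'e duality. So a class in $\operatorname{gr}^j_FH^{i+j}(U)$ has weight $2j$. But $U$ is smooth, so its weight is at least $i+j$. This proves the first statement.

If $O$ is open then $U$ is dense and open in $V$, and in particular connected. For $j>0$ the weight $2j$ part of $H^{2j}(U)$ is the image of the cohomology of a smooth compactification of $V$ \cite[Cor.~3.2.17]{De}. This map factors through $H^{2j}(V)=0$.
\end{proof}

\subsection{Rationality of the components}

We need the following case of the Ambro--Fujino extension of Koll\'ar's torsion-freeness theorem.

\begin{thm}[{\cite[Thm.~6.3]{Fu}}]\label{thm.torsion}
Let $f:M\to M'$ be projective with $M$ smooth, and let $\Delta\subset M$ be a reduced simple normal crossing divisor. The support of any non-zero local section of $R^if_*\omega_M(\Delta)$ contains the image of a stratum of $(M,\Delta)$.
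\end{thm}

Here the strata are the components of $M$ and of the intersections of components of $\Delta$.

\begin{prop}\label{prop.vanishing}
We have $R^if_*\cO_S=0$ for $i>0$. If $O$ is open then $f$ has connected fibres.
\end{prop}

\begin{proof}
We prove this over $\fg\times O'$ for each orbit $O'\subset\overline O$, by descending induction on $\dim O'$. For $O'=O$ there is nothing to prove. Otherwise take the slice $V$. By equivariance and smooth base change we may replace $f$ with $f:S'\to\fg\times V$, and by induction both statements hold away from $\fg\times\{0\}$.

Let $S_E\subset\fg\times E$ be the restriction of $S$ to $E$. It is a subbundle with quotient $T_Y(-\log D)|_E$, so its Koszul resolution gives a spectral sequence
$$\C[\fg]\otimes H^i\big(E,\Omega_Y^j(\log D)|_E\big)\;\Longrightarrow\;H^{i-j}(S_E,\cO).$$
By Lemma \ref{lem.hodge} we get $H^i(S_E,\cO)=0$ for $i>0$. If $O$ is open we also get that $\C[\fg]\to H^0(S_E,\cO)$ is surjective. Then the Stein factorization of $S_E\to\fg$ shows that its fibres are connected. This is the second statement.

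It remains to pass from $S_E$ to $S'$. Taking determinants in \eqref{eq.normal} gives $\omega_{S'}=\cO_{S'}(-D')$, where we pull divisors back to $S'$ without changing notation. So there is an exact sequence
$$0\to\omega_{S'}(D'-E)\to\cO_{S'}\to\cO_{S_E}\to0.$$
For $i>0$ the sheaf $R^if_*\omega_{S'}(D'-E)$ is supported on $\fg\times\{0\}$, by induction. Since $D'$ has simple normal crossings, no stratum of $(S',D'-E)$ is contained in $S_E$. So this sheaf is zero by Theorem \ref{thm.torsion}. Hence $R^if_*\cO_{S'}$ injects into $R^if_*\cO_{S_E}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sing}(b)]
The map $f$ factors as a resolution of the normalization of $Z_O$ followed by a finite map. So Proposition \ref{prop.vanishing} says that this normalization has rational singularities. If $O$ is open, it also says that the normalization map is a bijection. By Lemma \ref{lem.seminormal} it is then an isomorphism.
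\end{proof}

\section{Comparison to other constructions}\label{sec.compare}

Let $\fs\subset\fg$ be a Kostant section, and put $Z_\fs=Z\cap(\fs\times X)$. Hausel and Rychlewicz \cite{HR} identified $Z_\fs$ with the spectrum of $H^*_G(X)$ when $X$ is projective and a regular nilpotent has finitely many zeros. Rychlewicz \cite{Ry} showed that $\C[Z_\fs]\cong H^*_G(X)$ for a wider class of actions, including all smooth projective spherical varieties. He points out that this makes the ring $\C[Z_\fs]$ reduced without proving that the scheme is. In the spherical case we can say more.

\begin{cor}
If $X$ is spherical then $Z_\fs$ is reduced and semi log canonical.
\end{cor}

\begin{proof}
The map $G\times\fs\to\fg$ is smooth, hence so is $G\times Z_\fs\to Z$. Apply Theorem \ref{thm.sing}(a).
\end{proof}

Next take $X=G/P\times G/Q$ for two parabolic subgroups. Then $Z$ is the fibre product $\widetilde\fg_P\times_\fg\widetilde\fg_Q$ of two partial Grothendieck--Springer maps. By the Bruhat decomposition it always has dimension $\dim G$, so Theorem \ref{thm.sing} gives:

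\begin{cor}
The scheme $\widetilde\fg_P\times_\fg\widetilde\fg_Q$ is semi log canonical if and only if $G/P\times G/Q$ is spherical.
\end{cor}

These pairs $(P,Q)$ are classified in \cite{St}. For every pair, Theorem \ref{thm.count} bounds the number of double cosets over $\fo/\varpi^m$, the count studied in \cite{OPV} for Borel subgroups of $\GL_k$.

Finally, Theorem \ref{thm.jets}, Lemma \ref{lem.burnside} and Theorem \ref{thm.mustata} give a bound for the moment map in any complexity.

\begin{cor}
If $G$ acts non-trivially on $X$, then the log canonical threshold of $\Lambda\subset T^*X$ is at least the dimension of a general $B$-orbit in $X$.
\end{cor}

\end{document}
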